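\documentclass[12pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{booktabs}
\usepackage{natbib}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{assumptions}[theo]{Assumptions}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\Qn}{Q_{\mathrm{noisy}}}
\newcommand{\Qe}{Q_{\mathrm{exact}}}

\begin{document}
\title{The query complexity of approximate equilibria in zero-sum matrix games}
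\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how many entries of an $n\times n$ zero-sum game have to be
inspected in order to find an $\eps$-equilibrium. The sublinear algorithm of
Grigoriadis and Khachiyan (1995) uses $O(n\eps^{-2}\log n)$ queries. We show
that the correct order, for failure probability $\delta$, is
\[
   \frac{n}{\eps^2}\,\log\frac{\min\{n,\eps^{-1}\log n\}}{\delta}.
\]
For fixed accuracy this is $n\log\log n$. The upper bound also holds for the
running time. It is attained by running softmax dynamics on small subgames only
and removing the resulting bias through averaging over several levels of
accuracy. The lower bound holds for noisy queries at every sufficiently small
$\eps$, and for exact queries whenever $\eps\ge n^{-1/2+\eta}$ and
$\delta\ge1/n$, where $\eta>0$ is arbitrary. As a consequence, finding nearly
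optimal strategies is harder by an unbounded factor than estimating the value of
the game.
\end{abstract}

\section{Introduction}

Many problems in optimization and learning, among them linear feasibility,
boosting and distributionally robust prediction, reduce to the approximate
solution of a two-player zero-sum game. When both players have $n$ pure
strategies the payoff matrix has $n^2$ entries, and it may be too expensive to
evaluate all of them. \cite{GK95} showed that deterministic algorithms have to
read a constant fraction of the matrix, while randomization permits a much
smaller effort: an $\eps$-equilibrium can be found with
$O(n\eps^{-2}\log n)$ queries and arithmetic operations.\\

Their method is a sampled form of multiplicative weights (see \cite{FS99}), and
it has been developed in several directions (e.g.\ \cite{NJLS09} for stochastic
mirror descent, \cite{ACFS02} for bandit feedback and \cite{CHW12} for linear
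classification and enclosing balls). Variance reduction improves the dependence
on $\eps$ (\cite{CJST19}), but needs passes over the whole matrix. To the best
of our knowledge the bound of Grigoriadis and Khachiyan has not been improved in
the sublinear regime, and it has remained open whether its factor $\log n$ is
necessary.\\

The available evidence points in both directions. A game with a single column
and noisy entries is a best arm identification problem. There the logarithm can
be removed entirely (\cite{EMM06}), and $n\eps^{-2}\log(1/\delta)$ is the exact
order (\cite{MT04}). Lower bounds of order $n\eps^{-2}$ with exact queries were
given by \cite{CHW12} for the related classification problem. On the other hand
\cite{HJZ22}, building on \cite{BHPQ17}, proved that learning $n$ distributions
simultaneously with a class of $2^d$ hypotheses takes at least order
$n\eps^{-2}\log(\min\{n,d\}/\delta)$ samples. If distributions are read as rows
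and hypotheses as columns, this yields a factor $\log\log n$ for noisy
queries.\\

The factor $\log n$ enters the classical analysis twice. First, multiplicative
weights replaces the maximum over the rows by the soft maximum
\[
   \Psi_\beta(u)=\frac1\beta\log\sum_i\exp(\beta u_i),
\]
whose bias can be as large as $\beta^{-1}\log n$. Second, an equilibrium has to
withstand all $n$ pure replies at once, which leads to a union bound. A
different regularizer only addresses the first point. The elimination schemes
that address the second point for bandits do not carry over, because a row that
is poor against one mixed strategy may be the best reply to the next.\\

In this paper we identify the exact order. With
\begin{equation}\label{eq:kappa}
   \kappa=\kappa(n,\eps)=\min\Big\{n,\frac{\log n}{\eps}\Big\}
\end{equation}
it equals $n\eps^{-2}\log(\kappa/\delta)$. Our algorithm uses the soft maximum
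only on subgames that are so small that the factor $\log n$ costs nothing. The
solution of such a subgame can be exploited by rows outside of it, but only by
polynomially many in $\eps^{-1}\log(n/\delta)$, and a union bound is needed
for these rows alone. They are located by a scan and added to the subgame. The
difficulty is that many rounds are required, whereas only a bounded number of
scans at accuracy $\eps$ can be afforded. We therefore arrange the rounds in a
binary tree in which coarse scans are frequent and fine scans are rare.

Solving a random subproblem and adding the few violated constraints is the idea
behind the linear programming algorithm of \cite{C95}, and enlarging a subgame
by replies of both players is the double oracle method of \cite{MGB03}. The
recursive reduction of the error is reminiscent of the boosting construction of
\cite{S90}.

Our results can be summarized as follows.
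\begin{enumerate}[label=(\roman*)]
\item We give an algorithm that finds an $\eps$-equilibrium with probability
$1-\delta$ using $O(n\eps^{-2}\log(\kappa/\delta))$ queries and operations,
even when the queries are noisy.
\item We prove a matching lower bound for noisy queries. It contains a term
$\log(1/\eps)$ in addition to $\log\log n$.
\item We prove the same lower bound for exact queries, in almost the entire
range of accuracies in which sublinear algorithms are known. In particular the
algorithm of Grigoriadis and Khachiyan is optimal for polynomially small $\eps$
in this range, and it is not optimal for $\eps=n^{-o(1)}$.
\end{enumerate}

\section{Methodology}

Let $A\in[0,1]^{n\times n}$ be an unknown payoff matrix. The row player
maximizes and the column player minimizes. For probability vectors $x,y$ on
$[n]=\{1,\dots,n\}$ put
\[
   \gap(x,y)=\max_i\,(Ay)_i-\min_j\,(A^\top x)_j ,
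   \qquad
   \val(A)=\min_y\max_i\,(Ay)_i .
\]
The pair $(x,y)$ is an \emph{$\eps$-equilibrium} if $\gap(x,y)\le\eps$. In that
case
\begin{equation}\label{eq:yopt}
   \max_i\,(Ay)_i\le\val(A)+\eps .
\end{equation}
A probability vector is \emph{$s$-uniform} if it is the empirical distribution
of a list of $s$ indices. Logarithms are natural unless a base is shown.
Algorithms may be randomized and adaptive, and they operate under the following
conditions.

\begin{assumptions}\label{ass}
~
\begin{enumerate}[label=\textnormal{(A\arabic*)},leftmargin=3.2em]
\item A query $(i,j)$ returns a random variable with values in $[0,1]$ whose
conditional mean, given the query and everything that preceded it, is $A_{ij}$.
\item The parameters satisfy $n\ge3$, $0<\eps\le1/2$ and $0<\delta\le1/3$.
\item A query, an arithmetic operation, an evaluation of $\exp$, a memory access
and a uniform random draw each take unit time.
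\end{enumerate}
\end{assumptions}

Condition (A1) includes \emph{exact} queries, which return $A_{ij}$ itself.
Condition (A3) matters only for statements about running time. We write
$\Qn(n,\eps,\delta)$ for the least $Q$ such that some algorithm makes at most
$Q$ queries and returns an $\eps$-equilibrium with probability at least
$1-\delta$, for every $A$ and every oracle satisfying (A1). The quantity
$\Qe(n,\eps,\delta)$ is defined in the same way for exact queries, so that
$\Qe\le\Qn$.\\

Our building block is the algorithm of \cite{GK95}, restricted to nonempty sets
$I,J\subseteq[n]$ of rows and columns. It runs for $s$ steps with
$\beta=(8s^{-1}\log n)^{1/2}$. In step $t$ it draws, independently, $i_t\in I$
and $j_t\in J$ from
\[
   p_t(i)\propto\exp\Big(\beta\sum_{r<t}\xi_r(i)\Big),
   \qquad
   p'_t(j)\propto\exp\Big(-\beta\sum_{r<t}\xi'_r(j)\Big).
\]
It then queries $(i,j_t)$ for all $i\in I$ and $(i_t,j)$ for all $j\in J$, and
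records the answers as $\xi_t(i)$ and $\xi'_t(j)$. Its output consists of the
empirical distributions $x$ of $i_1,\dots,i_s$ and $y$ of $j_1,\dots,j_s$,
together with $v=s^{-1}\sum_t\xi_t(i_t)\in[0,1]$. The following guarantee is
essentially known, and we prove it in the form in which we need it.

\begin{theo}[Softmax dynamics on a subgame]\label{theo:base}
Let $\alpha,\zeta\in(0,1)$ and $s\ge18\alpha^{-2}\log(4n/\zeta)$. With
probability at least $1-\zeta$ the output satisfies
\begin{equation}\label{eq:inner}
   (Ay)_i\le v+\alpha\quad(i\in I),
   \qquad
   (A^\top x)_j\ge v-\alpha\quad(j\in J).
\end{equation}
The number of queries is $s(|I|+|J|)$, and the running time has the same order.
\end{theo}

The choice $I=J=[n]$ gives the classical bound. For smaller sets the procedure
is cheaper, but \eqref{eq:inner} says nothing about the remaining rows and
columns. This bias has to be removed.

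\subsection{Removing the bias of a subgame}

Put $\alpha=\eps/4$ and $\Delta_l=(2/3)^l$, and let $d$ be the least integer
with $\Delta_d\le\eps/4$. Define
\begin{equation}\label{eq:param}
   R=2^d,\qquad
   s=\Big\lceil\frac{18}{\alpha^{2}}\log\frac{16Rn}{\delta}\Big\rceil,\qquad
   B=Rs,\qquad
   \rho=\frac{\delta}{16B^4},
\end{equation}
and $r_l=\lceil18\Delta_l^{-2}\log(1/\rho)\rceil$. If $n\le B^5$ we apply
Theorem~\ref{theo:base} to the whole game, with accuracy $\eps/2$ and failure
probability $\delta$. Otherwise we let each of $I_0$ and $J_0$ consist of
$\lceil n/B\rceil$ independent uniform draws from $[n]$. We keep two global
sets $I$ and $J$, which are initially $I_0$ and $J_0$ and can only grow, and we
call $\textsc{Refine}(d)$, which is defined as follows.

\medskip
\noindent$\textsc{Refine}(0)$ runs the softmax dynamics on the current sets
$I,J$ for $s$ steps and returns $(x,y,v)$.

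\medskip
\noindent$\textsc{Refine}(l+1)$ consists of four steps.
\begin{enumerate}[label=(\arabic*)]
\item Compute $(x',y',v')=\textsc{Refine}(l)$.
\item \emph{Scan at level $l$.} For each $i\in[n]$ query row $i$ at $r_l$
columns drawn independently from $y'$, and add $i$ to $I$ if the mean answer
exceeds $v'+\alpha+\Delta_l/6$. For each $j\in[n]$ query column $j$ at $r_l$
rows drawn independently from $x'$, and add $j$ to $J$ if the mean answer is
below $v'-\alpha-\Delta_l/6$.
\item Compute $(x'',y'',v'')=\textsc{Refine}(l)$.
\item Return the average of $(x',y',v')$ and $(x'',y'',v'')$.
\end{enumerate}
If $|I|$ or $|J|$ exceeds $5n/B$ after a scan, the algorithm stops with an
arbitrary output.\\

A row that gains noticeably against $y'$ is added in step (2), and then it
cannot gain against $y''$. No row can therefore exploit both halves of the
average, and each level reduces the error by the factor $2/3$. Each level also
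doubles the number of calls below it. Since the cost of a scan grows by the
factor $9/4>2$ from one level to the next, the finest scan dominates the total.

\begin{theo}[Upper bound]\label{theo:upper}
Under Assumptions~\ref{ass} the algorithm returns an $\eps$-equilibrium with
probability at least $1-\delta$. Its number of queries and its running time are
always at most
\[
   C\,\frac{n}{\eps^2}\log\frac{\kappa}{\delta},
\]
where $C$ is an absolute constant and $\kappa$ is given by \eqref{eq:kappa}.
\end{theo}

\subsection{A matching lower bound: noisy queries}\label{sec:hard}

We construct a game that consists of many independent search problems, all of
which have to be solved correctly. Fix $\eta\in(0,1/2)$ and $\Gamma\ge4$, and
suppose that $n$ is large and that $\gamma:=\Gamma\eps\le1/8$. Put
\[
   a=\Big\lfloor\min\Big\{\frac1{2\gamma},n^{\eta/4}\Big\}\Big\rfloor,\quad
   b=\Big\lfloor\frac\eta4\log_2n\Big\rfloor,\quad
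   k=ab,\quad
   h=\Big\lfloor\frac n{4k}\Big\rfloor,\quad
   M=2hk,
\]
so that $n/4\le M\le n/2$. There are $M$ \emph{search rows}, divided into $k$
groups of size $2h$. Row $i$ lies in group $g(i)\in[k]$ and has a type
$\tau_i\in\{-1,1\}$. Each group contains $h$ rows of either type.

Split $[k]$ into $a$ blocks of size $b$. Let $\mathcal Z$ be the set of all
$z\in\{-1,0,1\}^k$ whose support is exactly one block, so that
$|\mathcal Z|=a2^b\le n^{\eta/2}$. These vectors index the columns, and we put
\[
   \mu_{iz}=\frac12+\frac14\tau_iz_{g(i)} .
\]
Independently for each group, with probability $1/2$ the group is left
\emph{empty}, and otherwise one of its rows, chosen uniformly, is \emph{marked}.
We call this random configuration $\omega$ and define
\[
   A^\omega_{iz}=\mu_{iz}+\gamma\,\one\{i\text{ is marked}\}.
\]

Every $u\in[-1/a,1/a]^k$ is the mean of a distribution on $\mathcal Z$: choose
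a block uniformly, and on it independent signs with means $au_g$. Let
$y^\omega$ be such a distribution with $u_g=-2\gamma\tau_i$ if group $g$
contains the marked row $i$, and $u_g=0$ if it is empty. Then
\begin{equation}\label{eq:value}
   \max_i\,(A^\omega y^\omega)_i\le\frac12+\frac\gamma2 .
\end{equation}
In each group the column player can thus lower the payoff of one type at the
expense of the other. She has to lower the type of the marked row whenever
there is one. A group in which she has found nothing must therefore be searched
until the chance of an overlooked mark is of order $\delta/k$.

\begin{theo}[Lower bound for noisy queries]\label{theo:noisy}
There are absolute constants $c,\eps_0>0$ and $n_0$ such that for $n\ge n_0$,
$\eps\le\eps_0$ and $\delta\le1/3$,
\[
   \Qn(n,\eps,\delta)\ge c\,\frac{n}{\eps^2}\log\frac\kappa\delta .
\]
\end{theo}

\subsection{A matching lower bound: exact queries}

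Noise can be simulated by replacing each column by many copies with independent
Bernoulli entries. This does not by itself give a reduction, because the column
player might neutralize a marked row by placing her mass on entries that she
has seen to be zero. We prevent this with additional deterministic rows that
force every good strategy to be spread out. They play the role of the examples
of \cite{A94}, which show that nearly optimal strategies may need support of
order $\eps^{-2}\log n$.

\begin{theo}[Lower bound for exact queries]\label{theo:exact}
For every $\eta\in(0,1/2)$ there are $c,\eps_0>0$ and $n_0$ such that for
$n\ge n_0$, $n^{-1/2+\eta}\le\eps\le\eps_0$ and $1/n\le\delta\le1/3$,
\[
   \Qe(n,\eps,\delta)\ge c\,\frac{n}{\eps^2}\log\frac\kappa\delta .
\]
\end{theo}

Together the three theorems determine the complexity.

\begin{cor}[Order of the query complexity]\label{cor:main}
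In the ranges of Theorems~\ref{theo:noisy} and~\ref{theo:exact}, respectively,
both $\Qn$ and $\Qe$ are of order $n\eps^{-2}\log(\kappa/\delta)$. In
particular, for every sufficiently small fixed $\eps$ and for $\delta=1/3$, the
number of queries and the time needed to find an $\eps$-equilibrium are
$\Theta(n\log\log n)$.
\end{cor}

\begin{rem}[Scope of the results]
~
\begin{itemize}
\item[(1)] The exponent $1/2$ in Theorem~\ref{theo:exact} cannot be increased,
since $\Qe\le n^2$. We do not determine $\Qe$ when $\eps=n^{-1/2+o(1)}$ or
smaller.
\item[(2)] Every game has $\eps$-equilibria with supports of size
$O(\min\{n,\eps^{-2}\log n\})$ (\cite{A94}, \cite{LY94}). Up to a constant
factor, $\log\kappa$ is the logarithm of this support size.
\item[(3)] By repeating rows or columns, Theorem~\ref{theo:upper} applies to
rectangular games, with $n$ the larger of the two dimensions.
\item[(4)] Constants have not been optimized, and the recursion is used only
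when $n>B^5$. The improvement is asymptotic, and we make no claim about games
of moderate size.
\end{itemize}
\end{rem}

\section{Comparison of the Bounds}

Table~\ref{tab} evaluates the bounds for $\delta=1/3$. Its last column refers to
the easier task of estimating $\val(A)$ to within $\eps$, for which known bandit
techniques give $O(n\eps^{-2})$ queries (see Appendix~\ref{sec:value}). Since
$\kappa\ge\log n$, the ratio between the costs of the two tasks tends to
infinity throughout the range of Corollary~\ref{cor:main}.

\begin{table}[h]
\centering
\caption{Number of queries divided by $n\eps^{-2}$.}\label{tab}
\begin{tabular}{lccc}
\toprule
Accuracy & Classical algorithm & Optimal order & Value only\\
\midrule
$\eps$ small and fixed & $\log n$ & $\log\log n$ & $O(1)$\\
$\eps=\exp(-\sqrt{\log n})$ & $\log n$ & $\sqrt{\log n}$ & $O(1)$\\
$\eps=n^{-c}$, $0<c<1/2$ & $\log n$ & $\log n$ & $O(1)$\\
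\bottomrule
\end{tabular}
\end{table}

\section{Appendix}

\subsection{Estimation of the value}\label{sec:value}

The next statement is included for comparison only. It combines the forecaster
of \cite{AB10} with the implicit exploration estimate analyzed by \cite{N15}.

\begin{prop}\label{prop:value}
Under \textnormal{(A1)} and \textnormal{(A2)}, $\val(A)$ can be estimated to
within $\eps$, with probability at least $1-\delta$, from
$O(n\eps^{-2}\log(1/\delta))$ queries.
\end{prop}

\begin{proof}
Mirror descent on the simplex with potential $-2\sum_i\sqrt{p(i)}$, uniform
initial point and step size $\lambda$ satisfies, for all nonnegative loss
vectors $\hat\ell_t$ and every probability vector $x$,
\begin{equation}\label{eq:tsallis}
   \sum_{t\le T}\langle p_t-x,\hat\ell_t\rangle
   \le\frac{2\sqrt n}\lambda
   +\lambda\sum_{t\le T}\sum_ip_t(i)^{3/2}\hat\ell_t(i)^2 ,
\end{equation}
see \cite{ABL14}. Let both players use this rule with $\lambda=T^{-1/2}$. In
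step $t$ they draw $i_t$ and $j_t$ independently, and the query $(i_t,j_t)$
returns $\xi_t$. With $\nu=(nT)^{-1/2}$ the row player uses
\[
   \hat\ell_t(i)=\frac{(1-\xi_t)\one\{i=i_t\}}{p_t(i)+\nu},
\]
and the column player does the same with $\xi_t$ in place of $1-\xi_t$.

Let $x$ be an optimal row strategy and $v^*=\val(A)$. Then
\begin{align*}
   \sum_t(v^*-\xi_t)
   ={}&\sum_t\langle p_t-x,\hat\ell_t\rangle+\nu\sum_{t,i}\hat\ell_t(i)
   +\sum_t\big\{\langle x,\hat\ell_t\rangle-(1-v^*)\big\}.
\end{align*}
The right side of \eqref{eq:tsallis} is nonnegative with mean at most
$3\sqrt{nT}$. The second sum is nonnegative with mean at most $\sqrt{nT}$. For
the third sum put $z_t=\nu x(i_t)(1-\xi_t)/p_t(i_t)$. Then
$\nu\langle x,\hat\ell_t\rangle\le z_t/(1+z_t)\le\log(1+z_t)$, and the
conditional mean of $z_t$ is at most $\nu(1-v^*)$. Hence the third sum $S$
satisfies $\E e^{\nu S}\le1$, which gives $\E S_+\le1/\nu=\sqrt{nT}$. Together
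with the symmetric bound we obtain
$\E|T^{-1}\sum_t\xi_t-v^*|\le10\sqrt{n/T}$. For $T=\lceil1600n\eps^{-2}\rceil$
the error exceeds $\eps$ with probability at most $1/4$. The median of
$O(\log(1/\delta))$ repetitions has the required confidence.
\end{proof}

\subsection{Proof of Theorem \ref{theo:base}}

\begin{proof}
Consider $\Psi_\beta$ on $\R^I$ and put $S_t=\sum_{r\le t}\xi_r$. By Hoeffding's
lemma,
\[
   \Psi_\beta(S_t)-\Psi_\beta(S_{t-1})
   =\frac1\beta\log\sum_{i\in I}p_t(i)e^{\beta\xi_t(i)}
   \le\langle p_t,\xi_t\rangle+\frac\beta8 .
\]
Since $\Psi_\beta(0)\le\beta^{-1}\log n$ and $\max_iu_i\le\Psi_\beta(u)$, it
follows that
\begin{equation}\label{eq:regret}
   \max_{i\in I}S_s(i)-\sum_{t\le s}\langle p_t,\xi_t\rangle
   \le\frac{\log n}\beta+\frac{\beta s}8
   =\sqrt{\frac{s\log n}2}\le\frac{s\alpha}6 .
\end{equation}
The same argument gives
$\sum_t\langle p'_t,\xi'_t\rangle-\min_{j\in J}\sum_t\xi'_t(j)\le s\alpha/6$.

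Given the first $t-1$ steps, each of $\langle p_t,\xi_t\rangle$, $\xi_t(i_t)$
and $\langle p'_t,\xi'_t\rangle$ has mean $p_t^\top Ap'_t$. Thus the at most
$2n+2$ sequences
\begin{gather*}
   A_{ij_t}-\xi_t(i)\quad(i\in I),\qquad
   \xi'_t(j)-A_{i_tj}\quad(j\in J),\\
   \langle p_t,\xi_t\rangle-\xi_t(i_t),\qquad
   \xi_t(i_t)-\langle p'_t,\xi'_t\rangle
\end{gather*}
are martingale differences with values in $[-1,1]$. By Azuma's inequality all
their sums are at most $s\alpha/3$, except with probability
$4n\exp(-s\alpha^2/18)\le\zeta$. On this event \eqref{eq:regret} yields, for
$i\in I$,
\[
   (Ay)_i=\frac1s\sum_tA_{ij_t}
   \le v+\frac\alpha3+\frac\alpha6+\frac\alpha3\le v+\alpha .
\]
The bound for the columns follows in the same way.
\end{proof}

\subsection{Proof of Theorem \ref{theo:upper}}

The minimality of $d$ gives $\Delta_d>\eps/6$, and therefore
$R\le\Delta_d^{-2}\le36\eps^{-2}$. By \eqref{eq:param},
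\begin{equation}\label{eq:logB}
   \log B+\log\frac1\rho\le C\log\frac{\log n}{\eps\delta},
   \qquad
   B\ge\max\Big\{R,\frac{\log n}\eps,\log\frac8\delta\Big\}.
\end{equation}
If $n\le B^5$, correctness follows from Theorem~\ref{theo:base}, and the cost is
$O(n\eps^{-2}\log(n/\delta))$. Since $\log n\le5\log B$, this is within the
asserted bound for either value of the minimum in \eqref{eq:kappa}. From now on
let $n>B^5$, so that $\kappa=\eps^{-1}\log n$. Put $K=2B^3$.

Call a row $i$ \emph{outstanding for $y$} if
$(Ay)_i>\max_{i'\in I_0}(Ay)_{i'}$, and call a column $j$ \emph{outstanding for
$x$} if $(A^\top x)_j<\min_{j'\in J_0}(A^\top x)_{j'}$.

\begin{lemma}[Few outstanding replies]\label{lem:sample}
With probability at least $1-\delta/4$, every $B$-uniform $y$ has at most $K$
outstanding rows and every $B$-uniform $x$ has at most $K$ outstanding columns.
\end{lemma}

\begin{proof}
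For given $y$ fix $K$ rows with the largest values of $(Ay)_i$. If $I_0$
contains one of them, then fewer than $K$ rows are outstanding. The probability
that it contains none is at most $(1-K/n)^{n/B}\le e^{-2B^2}$. There are at
most $n^B\le e^{B^2}$ vectors that are $B$-uniform. Treating the columns in the
same way, we obtain the failure probability $2e^{-B^2}\le\delta/4$.
\end{proof}

The strategies returned at level $l$ are $2^ls$-uniform and hence $B$-uniform.
We say that a scan at level $l$ \emph{misses} row $i$ if this row is
outstanding for $y'$, satisfies $(Ay')_i>v'+\alpha+\Delta_l/3$, and its mean
answer does not exceed the threshold in step (2). It \emph{wrongly adds} row $i$
if the threshold is exceeded although $(Ay')_i\le v'+\alpha$. The definitions
for columns are symmetric.

\begin{lemma}[The regular event]\label{lem:event}
With probability at least $1-\delta$ all of the following hold.
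\begin{enumerate}[label=\textnormal{(\alph*)}]
\item The conclusion of Lemma~\ref{lem:sample} is valid.
\item Every executed call of $\textsc{Refine}(0)$ satisfies \eqref{eq:inner}.
\item No scan misses a row or a column.
\item The total number of wrong additions is at most $n/B$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are at most $R$ calls at level $0$ and fewer than $R$ scans.
Theorem~\ref{theo:base}, applied conditionally on the past with
$\zeta=\delta/(4R)$, shows that (b) fails with probability at most $\delta/4$.

Condition on the history before a scan at level $l$. By the Azuma--Hoeffding
inequality, the mean answer in a given row deviates from $(Ay')_i$ by
$\Delta_l/6$ or more in a given direction with probability at most
$\exp(-r_l\Delta_l^2/18)\le\rho$. Hence a given row is missed with probability
at most $\rho$, and it is wrongly added with probability at most $\rho$. The
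same is true for columns.

Event (a) depends only on $I_0$ and $J_0$. On it, each scan can miss only $2K$
rows and columns, and these are determined by the history. So the probability
that (a) holds and (c) fails is at most $2RK\rho\le4B^4\rho=\delta/4$. The
expected number of wrong additions is at most $2Rn\rho$. By Markov's inequality
(d) fails with probability at most $2RB\rho\le\delta/4$.
\end{proof}

\begin{lemma}[Reduction of the bias]\label{lem:invariant}
Suppose that \textnormal{(b)} and \textnormal{(c)} hold. Then the output of
every completed call of $\textsc{Refine}(l)$ satisfies \eqref{eq:inner} for the
sets $I,J$ at the start of that call, and
\begin{equation}\label{eq:outer}
   (Ay)_i\le v+\alpha+\Delta_l,
   \qquad
   (A^\top x)_j\ge v-\alpha-\Delta_l
   \qquad\text{for all }i,j\in[n].
\end{equation}
\end{lemma}

\begin{proof}
For $l=0$ this follows from (b), because $\Delta_0=1$ and $v$ and all entries
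of $A$ lie in $[0,1]$. Assume the claim for level $l$ and consider a call at
level $l+1$. For a row $i$ put
\[
   e'=(Ay')_i-v'-\alpha,\qquad e''=(Ay'')_i-v''-\alpha,
\]
so that $(Ay)_i-v-\alpha=(e'+e'')/2$. By induction $e',e''\le\Delta_l$.

If $i$ belongs to $I$ at the start of the call, then it does so at the start of
both recursive calls. Hence $e',e''\le0$, which proves \eqref{eq:inner}.

Now let $i$ be arbitrary. If $e'\le\Delta_l/3$, then
$(e'+e'')/2\le2\Delta_l/3=\Delta_{l+1}$. If $e'>\Delta_l/3$, then $i$ is
outstanding for $y'$, since $I_0\subseteq I$ and the first call satisfies
\eqref{eq:inner}. By (c) the row belongs to $I$ after the scan. Consequently
$e''\le0$ and $(e'+e'')/2\le\Delta_l/2\le\Delta_{l+1}$. Columns are treated
symmetrically.
\end{proof}

We can now complete the proof of Theorem~\ref{theo:upper}.

\begin{proof}
Consider the event of Lemma~\ref{lem:event}. A row that is added, but not
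wrongly, satisfies $(Ay')_i>v'+\alpha$. By Lemma~\ref{lem:invariant} it is
outstanding for $y'$. Hence (a) and (d) show that after every scan
\[
   |I|\le\Big\lceil\frac nB\Big\rceil+RK+\frac nB
   \le\frac{3n}B+2B^4\le\frac{5n}B ,
\]
and likewise for $J$. The algorithm is therefore never stopped, and
\eqref{eq:outer} gives $\gap(x,y)\le2\alpha+2\Delta_d\le\eps$.

The cost can be bounded without reference to this event. Because of the
stopping rule, the calls at level $0$ make at most $Rs\cdot10n/B=10n$ queries
in total. There are at most $2^{d-1-l}$ scans at level $l<d$, and each makes
$2nr_l\le38n\Delta_l^{-2}\log(1/\rho)$ queries. All scans together thus make at
most
\[
   19n\log\frac1\rho\sum_{l<d}2^{d-l}\Big(\frac94\Big)^{l}
   \le19n\Delta_d^{-2}\log\frac1\rho\sum_{t\ge1}\Big(\frac89\Big)^{t}
   \le5472\,\frac n{\eps^2}\log\frac1\rho
\]
queries, and \eqref{eq:logB} gives the asserted bound. If strategies are stored
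as lists of indices, a draw takes constant time and averaging is
concatenation, at a total cost of $O(dB)=O(n)$. The running time therefore
obeys the same bound.
\end{proof}

\subsection{Proof of Theorem \ref{theo:noisy}}

We use the notation of Section~\ref{sec:hard}. If $n^{\eta/4}\le1/(2\gamma)$,
then $k\ge n^{\eta/4}$ for large $n$. Otherwise
$k\ge\eta(32\Gamma\eps)^{-1}\log n$. In both cases, for $n$ large in terms of
$\eta$ and $\Gamma$,
\begin{equation}\label{eq:k}
   k\ge\kappa^{\eta/4}
   \qquad\text{and}\qquad
   \log\frac k{2600\,\delta}\ge\frac12\log\frac k\delta
   \ge\frac\eta8\log\frac\kappa\delta .
\end{equation}

Both lower bounds rest on one lemma. Consider an algorithm that makes at most
$Q\ge1$ queries of two kinds. An \emph{informative} query to the search row $i$
returns a fresh Bernoulli variable with parameter
$\mu+\gamma\one\{i\text{ is marked}\}$, where $\mu\in[1/4,3/4]$ is determined
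by the query. The answer to any other query is determined by the query and the
earlier answers. Let $\mathcal T$ be the transcript, including the internal
randomness of the algorithm, and let $T_i$ be the number of informative queries
to row $i$. Put
\[
   T_0=100\,Q/M ,
\]
so that at most $M/100$ rows have $T_i>T_0$. Probabilities include the random
choice of $\omega$. The logarithmic overhead expressed by the lemma is of the
kind found for noisy decision trees by \cite{FRPU94}, and the proof uses a
change of measure in a single row as in \cite{MT04}.

\begin{lemma}[Overlooked marks]\label{lem:mark}
Let $\mathcal E$ be a set of search rows that is determined by $\mathcal T$ and
satisfies $T_i\le T_0$ for all $i\in\mathcal E$. Let $\mathcal E_0$ consist of
the rows of $\mathcal E$ that lie in empty groups, and let $W$ be the event that
$\mathcal E$ contains a marked row. If
$\E[\one_{W^c}|\mathcal E_0|]\ge M/20$, then
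\[
   \Pr(W)\ge\frac k{2500}\exp(-10\gamma^2T_0).
\]
\end{lemma}

\begin{proof}
Let $\Lambda_i$ be the product, over the informative queries to row $i$, of the
likelihood ratios of the answers under the parameters $\mu+\gamma$ and $\mu$.
Take a configuration in which group $g(i)$ is empty, and modify it by marking
$i$. This multiplies its prior probability by $1/(2h)$ and the density of the
transcript by $\Lambda_i$. The event $W_i$ that $i$ is the only marked row in
$\mathcal E$ therefore has probability
\[
   \Pr(W_i)=\frac1{2h}\,
   \E\big[\Lambda_i\,\one\{i\in\mathcal E_0\}\,\one_{W^c}\big].
\]
The events $W_i$ are disjoint and contained in $W$.

If $i$ is not marked, an informative query to it multiplies $\Lambda_i^{-1}$ by
a factor with conditional mean
\[
   1+\frac{\gamma^2}{(\mu+\gamma)(1-\mu-\gamma)}\le e^{10\gamma^2},
\]
because $1/4\le\mu+\gamma\le7/8$. For each such configuration,
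$\Lambda_i^{-1}e^{-10\gamma^2T_i}$ is thus the final value of a nonnegative
supermartingale that starts at $1$. With $\lambda=e^{-10\gamma^2T_0}/100$,
Markov's inequality gives $\Pr(i\in\mathcal E_0,\ \Lambda_i<\lambda)\le1/100$.
Summation over $i$ yields
\[
   \Pr(W)\ge\frac\lambda{2h}\Big(\frac M{20}-\frac M{100}\Big)
   =\frac{\lambda k}{25}. \qedhere
\]
\end{proof}

For a distribution $y$ on $\mathcal Z$ with mean $u$, call row $i$
\emph{exposed} if $\tau_i$ is the sign of $u_{g(i)}$, where the sign of $0$ is
taken to be $1$. Each group has exactly $h$ exposed rows, and they satisfy
\begin{equation}\label{eq:exposed}
   \sum_zy_z\mu_{iz}=\frac12+\frac14|u_{g(i)}|\ge\frac12 .
\end{equation}
The expected number of empty groups is $k/2$. Hence, for any event $G$ and any
random $y$,
\begin{equation}\label{eq:count}
   \E\big[\one_G\cdot\#\{\text{exposed rows in empty groups}\}\big]
   \ge\frac M2\Big(\frac12-\Pr(G^c)\Big).
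\end{equation}

We turn to the theorem itself.

\begin{proof}
Take $\eta=1/4$ and $\Gamma=4$. Extend $A^\omega$ to an $n\times n$ matrix by
adding zero rows and repeating columns, and answer each query by a fresh
Bernoulli variable with the prescribed mean. We identify repeated columns with
their originals. Consider an algorithm with at most $Q$ queries and failure
probability at most $\delta$, and let $y$ be its column strategy. Let
$\mathcal E$ be the set of exposed rows with $T_i\le T_0$.

On $W$ some row earns at least $1/2+\gamma$, by \eqref{eq:exposed}. In view of
\eqref{eq:value} and $\gamma/2>\eps$, this violates \eqref{eq:yopt}. Hence
$\Pr(W)\le\delta\le1/3$, and \eqref{eq:count} gives
$\E[\one_{W^c}|\mathcal E_0|]\ge M/12-M/100\ge M/20$. By
Lemma~\ref{lem:mark},
\[
   Q=\frac{MT_0}{100}\ge\frac M{1000\gamma^2}\log\frac k{2500\,\delta}.
\]
The assertion follows from $M\ge n/4$ and \eqref{eq:k}.
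\end{proof}

\subsection{Proof of Theorem \ref{theo:exact}}

We use two known results. Here $B_2^D$ and $B_\infty^D$ denote the unit balls of
$\ell_2^D$ and $\ell_\infty^D$.
\begin{enumerate}[label=\textnormal{(F\arabic*)},leftmargin=3.2em]
\item There are absolute constants $c_0\in(0,1]$ and $D_0$ with the following
property. If $D\ge D_0$ and $D\log^2D\le N\le2^D$, then there are
$G_1,\dots,G_N\in\{-1,1\}^D$ such that the convex hull of
$\pm G_1,\dots,\pm G_N$ contains
$c_0\big(B_\infty^D\cap\sqrt{\log(N/D)}\,B_2^D\big)$. Independent uniform sign
vectors have this property with high probability (\cite{GH02}; see also
\cite{LPRT05}).
\item There is an absolute constant $C_1\ge1$ such that every random matrix
$\Xi$ with at most $M$ rows, at most $M$ columns and independent centered
entries in $[-1,1]$ satisfies $\E\|\Xi\|_{\mathrm{op}}^2\le C_1M$
(\cite{V18}, Section~4.4).
\end{enumerate}
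Put $C_0=16/c_0$ and $\Gamma=160C_0\sqrt{C_1}$, and take $\eps_0=1/(8\Gamma)$.
Let
\[
   D=\lceil n^{1-\eta}\rceil,\qquad N=\lfloor n/4\rfloor,\qquad H=\log(N/D).
\]
For large $n$ fact (F1) applies, and
\begin{equation}\label{eq:sizes}
   D\eps^2\ge n^\eta,\qquad
   1\le\frac\eta2\log n\le H\le\log n,\qquad
   |\mathcal Z|\,D\le M .
\end{equation}

We define a random matrix $A$ whose columns are the pairs
$j=(z,c)\in\mathcal Z\times[D]$. Given $\omega$, its entries in the search rows
are independent Bernoulli variables with means $A^\omega_{iz}$. We write
$\mu_{ij}=\mu_{iz}$. In addition there are $2N$ deterministic \emph{guard rows},
with entries
\[
   \frac12+\frac\gamma2\pm\frac18\Big(G_r(c)-\frac1D\sum_{c'}G_r(c')\Big)
   \in[0,1],\qquad r\in[N].
\]
As $M+2N\le n$, zero rows and exact copies of columns extend $A$ to an
$n\times n$ matrix. We again identify copies with their originals. A query is
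informative precisely when it reads an entry of a search row for the first time.

Put $\theta=1/2+\gamma/2+2\eps$. Call a column strategy $y$ \emph{guarded} if no
guard row earns more than $\theta$ against it. This property depends on $y$
alone.

\begin{lemma}[Guarded strategies are spread out]\label{lem:guard}
Let $n$ be large and let $y$ be guarded. Then $\|y\|_2\le2C_0\eps$, and every
set $S$ of at most $H/(16C_0\eps)^2$ columns has mass $y(S)\le1/8$.
\end{lemma}

\begin{proof}
Let $\bar y_c=\sum_zy_{(z,c)}$ and $w_c=\bar y_c-1/D$. The guard rows earn
$1/2+\gamma/2\pm\langle G_r,w\rangle/8$, so that $|\langle G_r,w\rangle|\le16\eps$
for all $r$. By (F1),
\[
   \langle f,w\rangle\le C_0\eps
   \qquad\text{for all }f\in B_\infty^D\cap\sqrt H\,B_2^D .
\]
This set contains $B_2^D$. Hence $\|w\|_2\le C_0\eps$ and
$\|y\|_2\le\|\bar y\|_2\le C_0\eps+D^{-1/2}\le2C_0\eps$.

Let $S'\subseteq[D]$ be the projection of $S$. Since $16C_0\eps\le1$, the vector
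$f=16C_0\eps\,\one_{S'}$ is admissible, and it gives $\sum_{c\in S'}w_c\le1/16$.
By \eqref{eq:sizes} we also have $|S'|/D\le n^{-\eta}\log n\le1/16$. Therefore
$y(S)\le\bar y(S')\le1/8$.
\end{proof}

It remains to combine this with Lemma~\ref{lem:mark}.

\begin{proof}
Consider an algorithm with at most $Q$ exact queries and failure probability at
most $\delta$, and let $y$ be its column strategy. If $T_0>H/(16C_0\eps)^2$,
then $Q\ge c\,n\eps^{-2}\log n$ by \eqref{eq:sizes}. This proves the theorem,
because $\log(\kappa/\delta)\le2\log n$. We may thus assume that
$T_0\le H/(16C_0\eps)^2$.

\emph{Step 1: the value of the game.} Let $y^*$ be the product of $y^\omega$ and
the uniform distribution on $[D]$. Every guard row earns exactly $1/2+\gamma/2$
against $y^*$. Since $\|y^*\|_2^2\le1/D$, inequality \eqref{eq:value} and
Hoeffding's inequality give
\[
   \Pr\Big(\val(A)>\frac12+\frac\gamma2+\eps\Big)
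   \le Me^{-2\eps^2D}\le ne^{-2n^\eta}\le\frac\delta{100}.
\]
By \eqref{eq:yopt}, the event $F=\{\max_i(Ay)_i>\theta\}$ has probability at
most $1.01\,\delta$.

\emph{Step 2: the set $\mathcal E$.} For a search row $i$ let $S_i$ be the set
of columns at which it was queried, so that $|S_i|=T_i$, and put
\[
   q_i=\sum_{j\in S_i}y_j\,(A_{ij}-\mu_{ij}).
\]
Exposed rows are defined through the marginal of $y$ on $\mathcal Z$. Let $U$ be
the event that $y$ is not guarded. On $U$ put $\mathcal E=\emptyset$. Otherwise
let $\mathcal E$ consist of the exposed rows with $T_i\le T_0$ and
$q_i\ge-\gamma/8$. This set is determined by the transcript.

\emph{Step 3: a marked row in $\mathcal E$ leads to failure.} Given
$(\omega,\mathcal T)$, the entries that were not queried are independent and
have their original distributions. If $i\in\mathcal E$ is marked, then
\eqref{eq:exposed} and Lemma~\ref{lem:guard} give
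\[
   \E\big[(Ay)_i\mid\omega,\mathcal T\big]
   =\sum_jy_j\mu_{ij}+q_i+\gamma\big(1-y(S_i)\big)
   \ge\frac12+\frac{3\gamma}4\ge\theta+\frac\gamma8 .
\]
The conditional variance is at most $\|y\|_2^2/4\le C_0^2\eps^2$. By Chebyshev's
inequality, $F$ has conditional probability at least
$1-64C_0^2/\Gamma^2\ge0.99$ on $W$. Moreover $U\subseteq F$. Hence
\begin{equation}\label{eq:UW}
   \Pr(U\cup W)\le\frac{\Pr(F)}{0.99}\le1.03\,\delta\le0.35 .
\end{equation}

\emph{Step 4: few rows have small $q_i$.} Let $\Xi=A-\E[A\mid\omega]$,
restricted to the search rows and the columns in $\mathcal Z\times[D]$. For an
unmarked row, $q_i=\E[(\Xi y)_i\mid\omega,\mathcal T]$. Jensen's inequality,
Lemma~\ref{lem:guard} and (F2), applied conditionally on $\omega$, yield
\[
   \E\Big[\one_{U^c}\sum_{i\text{ unmarked}}q_i^2\Big]
   \le\E\big[\one_{U^c}\|\Xi y\|_2^2\big]
   \le4C_0^2\eps^2\,C_1M .
\]
The expected number of unmarked rows with $q_i<-\gamma/8$, counted on $U^c$, is
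therefore at most $256C_0^2C_1M/\Gamma^2=M/100$.

\emph{Step 5: conclusion.} Apply \eqref{eq:count} with $G=(U\cup W)^c$, and
discard the rows with $T_i>T_0$ and those counted in Step~4. By \eqref{eq:UW},
\[
   \E\big[\one_{W^c}|\mathcal E_0|\big]
   \ge\frac M2\,(0.5-0.35)-\frac M{100}-\frac M{100}\ge\frac M{20}.
\]
Lemma~\ref{lem:mark} and \eqref{eq:UW} now give
$1.03\,\delta\ge k\,e^{-10\gamma^2T_0}/2500$, and hence
\[
   Q=\frac{MT_0}{100}\ge\frac M{1000\gamma^2}\log\frac k{2600\,\delta}.
\]
Together with $M\ge n/4$ and \eqref{eq:k} this proves the theorem.
\end{proof}

\end{document}
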